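# The circular Brennan conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the universal integral means spectrum of conformal maps satisfies $B(t)=|t|-1$ for all complex $t$ with $|t|\ge2$, and $B(t)<|t|^2/4$ for $0<|t|<2$. The first statement is the circular Brennan conjecture. We obtain it with an absolute constant and no loss in the exponent. We deduce the corresponding results for maps with a $k$-quasiconformal extension, and show that the bound $1+k^2$ for the dimension of $k$-quasicircles is not sharp for any $0<k<1$.

## 1. Introduction

Let $\Sigma$ be the class of univalent functions $g(w)=w+O(1/w)$ on $|w|>1$. Take the branch of $\log g'$ that vanishes at infinity. For $t\in\mathbb C$ put $|g'^{\,t}|=\exp\Re(t\log g')$ and
$$M_t(g,r)=\int_0^{2\pi}|g'(re^{i\theta})^t|\,d\theta,\qquad \beta_g(t)=\limsup_{r\downarrow1}\frac{\log M_t(g,r)}{\log(1/(r-1))}.$$
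Let $B(t)=\sup_{g\in\Sigma}\beta_g(t)$. Let $B_k(t)$ be the supremum over those $g$ that have a $k$-quasiconformal extension, $0<k<1$. Real exponents measure expansion and compression at the boundary. Non-real exponents also measure rotation.

Brennan's conjecture [6] is the statement $B(-2)=1$. The **circular Brennan conjecture** asserts that $B(t)=1$ on the whole circle $|t|=2$. It goes back to Becker and Pommerenke [3] and to Binder; see [14, Conjecture 1.1] and [10]. The stronger complex Kraetzer conjecture predicts $B(t)=|t|^2/4$ for $|t|\le2$.

### Previous results

*Real exponents.* OpenAI [12] proved $B(-2)=1$ and $B(-1)<1/4$. Binder, Ivrii, Prause and Smirnov [5] simplified the method and proved $B(t)\le t^2/4$ on $[-2,2]$. They announced strict inequality for real $0<|t|<2$. Hedenmalm [8] used the method to show that the maximal asymptotic variance is less than $1$.

*Complex exponents.* Binder [4] proved a phase transition for large $|t|$. Hedenmalm and Shimorin [9] obtained non-sharp upper bounds; see also [10]. Baranov and Hedenmalm [2] proved $B(2-s)\le1-\Re s+O(|s|^2\log(1/|s|))$. To my knowledge, the circular conjecture was known only at $t=\pm2$.

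*Quasiconformal extensions.* Prause and Smirnov [15] proved $B_k(t)\le k^2t^2/4$ for real $t\ge2/(1+\sqrt{1-k^2})$. Prause [14] obtained sharp integrability for a range of complex $t$. Hedenmalm [7] proved $B_k(t)\le(1+7k)^2k^2|t|^2/4$.

Let $\mathcal D(k)$ be the supremum of the Hausdorff dimensions of $k$-quasicircles. Astala [1] conjectured $\mathcal D(k)=1+k^2$. Smirnov [16] proved the upper bound, and Ivrii [11] showed that it is strict for small $k$.

### Results

**Theorem 1.** There is an absolute constant $C$ such that, for all $g\in\Sigma$, $1<r\le2$ and complex $t$ with $|t|\le2$,
$$M_t(g,r)\le C(r-1)^{-|t|^2/4}.$$

**Theorem 2.** For each complex $t$ with $0<|t|<2$ there are $\beta'<|t|^2/4$ and $C_t$ such that $M_t(g,r)\le C_t(r-1)^{-\beta'}$ for all $g\in\Sigma$ and $1<r\le2$.

**Corollary 3.** Let $t\in\mathbb C$ and $0<k<1$.

1. $B(t)=|t|-1$ for $|t|\ge2$, and $B(t)<|t|^2/4$ for $0<|t|<2$.
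2. Every bounded conformal map $\phi$ of the unit disk satisfies $\int_{\mathbb D}|\phi'^{\,t}|\,dA<\infty$ for $|t|<2$.
3. $B_k(t)=k|t|-1$ for $k|t|\ge2$, and $B_k(t)<k^2|t|^2/4$ for $0<k|t|<2$.
4. $\mathcal D(k)<1+k^2$.

Thus the circular Brennan conjecture is true, while the complex Kraetzer conjecture fails at every $t$ with $0<|t|<2$. We do not determine $B(t)$ there.

### Method

We use the key idea of [5, 12]: compare the maxima and saddles of a potential with a pole at a target $\xi$, then integrate over $\xi$ to get a signed area inequality.

For non-real $t$ the potential is $\varphi(y)-\Re(\tau\log(f-\xi))$ with $\tau\notin\mathbb R$, and it is multivalued. Its critical values give the weight $|f'^{\,t}|$ only on the sheet selected by $\log f'$. The index theorem used in [5] does not distinguish sheets. We replace it by a count along curves, together with a continuous family of critical values. A topological lemma on tripods shows that this family stays on the correct sheet.

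A tapered potential, as in case (I) below, also appears in [8]. Section 7 follows the scheme of [8], which combines a height gain at saddles with a rigidity statement.

## 2. Setting

Let $t$ be non-real with $|t|\le2$. Our constants will be locally uniform in $t$, so real exponents follow by continuity. Put
$$\beta=\frac{|t|^2}4,\qquad q=\frac{|2-t|^2}4,\qquad \tau=\frac4{2-\bar t},\qquad p=2-\Re t.$$
Then $|\tau|\ge1$, $\Re\tau>0$, $\Im\tau\ne0$, and
$$q\tau=2-t,\qquad q|\tau|^2=4,\qquad q-p=\beta-1,\tag{1}$$
$$\max(p,\,|\Im t|,\,1-\beta)\le|2-t|=q|\tau|=4/|\tau|.\tag{2}$$
In particular $|\tau|^{1-\beta}\le|\tau|^{4/|\tau|}$ is bounded by an absolute constant.

**The map.** Fix $g\in\Sigma$ and $0<\delta\le1/4$. Define $f$ by
$$f(w+1/w-i\delta)=g(w).$$
It is univalent off the segment $[-2,2]-i\delta$, hence near the closure of the upper half-plane $\mathbb H$. Normalize $\log f'$ to vanish at infinity, and write
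$$z=x+iy,\qquad N=f''/f',\qquad H=|f'^{\,t}|,\qquad Q=(-3,3)\times(0,1).$$
The standard distortion estimates give, with absolute constants,
$$|f-z|+y|N|\le C\ \text{ on }\mathbb H,\qquad |\log f'|+|N|\le C/|z|\ \text{ on }\mathbb H\setminus Q.\tag{3}$$
Fix an absolute constant $\rho$ such that $|f|<\rho$ on $\overline Q$ and $|f|+|f'|<\rho$ on $\partial Q\cap\mathbb H$.

**The potential.** We use two strictly concave functions of $y>0$.

- **Case (I):** $\varphi=|\tau|y+2\log y-\log(y+\delta)$, and $\beta'=\beta$.
- **Case (II):** $\varphi=|\tau|y+(1-\varepsilon)\log y$, and $\beta'=\beta-q\varepsilon$, where $0<\varepsilon\le\min(\frac12,\frac{\beta}{2q})$.

In case (I), constants $C$ are absolute. In case (II), $t$ lies in a compact set $K\subset\{0<|t|<2\}$, and constants may depend on $K$. Any other dependence of $C$ is shown by a subscript.

Put $a=1/\varphi'$ and $m=e^{q\varphi}a^{-p}$. In both cases $a\le\min(2y,1/|\tau|)$ and $a'>0$. With $s=y/(y+\delta)$, direct calculation gives
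$$\text{(I)}\qquad a'\le\frac{2-s^2}{(2-s)^2}\le1,\qquad m=e^{q|\tau|y}(|\tau|y+2-s)^p s^q\,y^{\beta-1},$$
$$\text{(II)}\qquad a'\le1+2\varepsilon,\qquad m=e^{q|\tau|y}(|\tau|y+1-\varepsilon)^p\,y^{\beta'-1}.$$
Let $y_1\ge1$ be any absolute constant. By (2), $m\le Cy^{\beta'-1}$ on $(0,y_1]$. Moreover,
$$|\tau|am\le C\ \text{ on }(0,y_1],\qquad \beta\int_0^{y_1}m\,(1+|\tau|a')\,dy\le C.\tag{4}$$
This is clear in case (II). In case (I), the first bound follows from $|\tau|a\le2(|\tau|y)^{1-\beta}$. For the second, split the integral at $1/|\tau|$. Below that point use $a'\le1$. Above it use $m\le C|\tau|^{1-\beta}$ and $\int|\tau|a'\le1$.

**The critical-point map.** Define
$$G=f-i\tau a(y)f',\qquad W=1-i\tau aN.$$
Since $G_z=f'(W-\tau a'/2)$ and $G_{\bar z}=f'\tau a'/2$, we have
$$j:=\frac{\det DG}{|f'|^2}=|W|^2-a'\,\Re(\bar\tau W).\tag{5}$$
For a target $\xi\in\mathbb C$, put
$$R(z)=\frac{i\tau f'(z)}{f(z)-\xi}.$$
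Then $G(z)=\xi$ if and only if $R(z)=1/a(y)$.

## 3. A lemma on tripods

A *tripod* consists of three simple arcs $Z_n:[0,1]\to\mathbb C$, $n=1,2,3$. They start at $0$, are otherwise disjoint, and have distinct initial directions $e^{i\theta_n}=\lim_{s\to0}Z_n(s)/|Z_n(s)|$. Let $\alpha_n(Z)$ be the value at the tip $s=1$ of the continuous argument of $Z_n$ that starts at $\theta_n$.

**Lemma 4.** Let $Z$ and $F$ be tripods with the same numbers $\theta_n$ and the same piecewise monotone heights $v_n=\Im Z_n=\Im F_n$. Suppose they lie in a strip $v_-\le\Im\le v_+$, where $v_-<0<v_+$, with all tips on its boundary. Then $|\alpha_n(F)-\alpha_n(Z)|<\pi$ for at least two values of $n$.

*Proof.* Corresponding tips lie in the same open half-plane. So there are integers $k_n$ with $|\alpha_n(F)-\alpha_n(Z)-2\pi k_n|<\pi$. We must show that two of them vanish. We use three facts.

(i) If $v_n$ does not change sign, then $k_n=0$. Indeed, both arguments stay in one interval $[l\pi,(l+1)\pi]$.

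(ii) Removing a terminal piece on which $v_n\ne0$ does not change $k_n$.

(iii) If there are tips on both sides of the strip, then $k_1=k_2=k_3$.

To see (iii), prolong the arms of either tripod by radial rays. Their logarithms, and the translates of these by $2\pi i\mathbb Z$, are disjoint simple curves crossing the plane from left to right. They have the same vertical order at both ends. Choose representatives with $\theta_n<\theta_l<\theta_n+2\pi$. Then $\alpha_n<\alpha_l<\alpha_n+2\pi$. If the tips $n$ and $l$ lie on opposite sides, this forces $\lfloor\alpha_l/\pi\rfloor=\lfloor\alpha_n/\pi\rfloor+1$ for both tripods. Hence $k_n=k_l$.

Mark finitely many interior points that divide the arms into pieces of weakly monotone height. We induct on the number of marked points.

*Case 1: all tips lie on one side, say the top.* If all heights are nonnegative, use (i). Otherwise the minimum height is negative and is attained at a marked point. Cut that arm there, and raise $v_-$ to this height. The new tripods have fewer marked points and have tips on both sides. By induction and (iii), all three new integers vanish. Two arms were not altered, so we are done.

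*Case 2: there are tips on both sides.* By (iii), it suffices to find one vanishing $k_n$. If no marked point has nonzero height, use (i). Otherwise we may assume by symmetry that the greatest height $v'$ of a marked point is positive. Cut one arm at a marked point of height $v'$. Shorten each other arm that ends on the top, along its last piece, until it ends at height $v'$. Lower $v_+$ to $v'$.

By induction, two of the new integers vanish. At least one of them belongs to an arm other than the first one cut. By (ii), that integer has not changed. ∎

## 4. A continuous family of critical values

Fix $\xi=f(z_\xi)$ with $z_\xi\in\mathbb H$ and $|\xi|\le\rho$. In this section, $O(1)$ terms may depend on all fixed data. Let
$$X=\{(z,\zeta)\in\overline{\mathbb H}\times\mathbb C:\ e^\zeta=f(z)-\xi\}.$$
This is the universal cover of $\overline{\mathbb H}\setminus\{z_\xi\}$. Since $f$ is univalent, $\zeta$ is injective on $X$. Write $\operatorname{Log}$ for the principal logarithm. By (3), for all large $r_0$,
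$$\zeta-\operatorname{Log}z\ \text{ changes by }O(1)\text{ along any path in }X\cap\{|z|\ge r_0\}.\tag{6}$$

For $\lambda\ge|\tau|$ define
$$\Phi_\lambda=\lambda z-i\tau\zeta,\qquad u_\lambda=\Im\Phi_\lambda=\lambda y-\Re(\tau\zeta).$$
Note that $d\Phi_\lambda/dz=\lambda-R$.

Choose an absolute constant $Y\ge2$ such that $\Im(f-\xi)\ge1$ and $|R|\le|\tau|/2$ for $y\ge Y$. Let $D\subset X$ be the lift of $\{y\ge Y\}$ on which $0<\Im\zeta<\pi$.

On $D$ we have $|\Phi_\lambda'-\lambda|\le\lambda/2$. So $\Phi_\lambda$ is a bi-Lipschitz map of $D$ onto the region above a graph. The height of this graph is at most $\lambda Y+\pi|\tau|$. It tends to $-\infty$ at both ends because $\Re\tau>0$. Thus, locally uniformly in $\lambda$,
$$\Phi_\lambda(D)\ \text{ contains all but a bounded part of each half-plane }\{\Im\omega\ge c\}.\tag{7}$$

Let $c(\lambda)$ be the infimum of the numbers $c$ for which $(\Phi_\lambda|_D)^{-1}$ continues from a high half-plane to a holomorphic map
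$$\Psi_\lambda:\{\Im\omega>c\}\to X\cap\{y>0\}.$$
Liouville's theorem, applied to $z\circ\Psi_\lambda$, shows that $c(\lambda)>-\infty$. By the identity theorem, $\Phi_\lambda\circ\Psi_\lambda$ is the identity, and $\Psi_\lambda=(\Phi_\lambda|_D)^{-1}$ for large $|\omega|$. Put $U_\lambda=\Psi_\lambda(\{\Im\omega>c(\lambda)\})$.

**Proposition 5.**

(a) The function $c(\lambda)$ is continuous, and $\Psi_\lambda(\omega)$ is jointly continuous on $\{\Im\omega>c(\lambda)\}$.

(b) $U_\lambda$ is a component of $\{u_\lambda>c(\lambda)\}$. Its boundary is a simple curve $\gamma$. The two tails of $\gamma$ lie in $D$, and along them $x\to\pm\infty$ and $y\to\infty$.

(c) $c(\lambda)\ge\lambda\,\Im z_\xi-O(1)$ as $\lambda\to\infty$.

(d) There is a countable set $\mathcal C$, independent of $\lambda$, with the following property. If $c(\lambda)\notin\mathcal C$, then $\gamma$ contains a point $(z,\zeta)$ with $y>0$, $R(z)=\lambda$, and
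$$\zeta=\operatorname{Log}(i\tau/\lambda)+\log f'(z).\tag{8}$$

The equation $R(z)=\lambda$ gives (8) only modulo $2\pi i$. The exact equality is the main point.

*Proof of (a).* Suppose $\lambda_n\to\lambda$ and $c(\lambda_n)<c$. The functions $z\circ\Psi_{\lambda_n}$ map $\{\Im\omega>c\}$ into $\mathbb H$ and converge on a high half-plane. By Vitali's theorem they converge locally uniformly to a map into $\mathbb H$. Then $\zeta=(\lambda_nz-\omega)/(i\tau)$ also converges. Hence $c(\lambda)\le c$ and $\Psi_{\lambda_n}\to\Psi_\lambda$.

Conversely, let $c>c(\lambda)$ and let $T$ be large. On the compact set $\{\Im\omega\ge c,\ |\omega|\le2T\}$, the values of $\Psi_\lambda$ are interior noncritical points. For $\lambda'$ near $\lambda$, the implicit function theorem gives a nearby holomorphic right inverse of $\Phi_{\lambda'}$ on this set. By local uniqueness it equals $(\Phi_{\lambda'}|_D)^{-1}$ where $|\omega|\ge T$. By (7), $c(\lambda')\le c$.

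*Proof of (b).* Drop the subscript $\lambda$ and write $c=c(\lambda)$. We first show that $\Psi$ is bounded on each half-disk $V=\{\Im\omega>c,\ |\omega-ic|<T\}$.

Choose $r_0$ in (6) so that $|z|<r_0$ at some point of $\Psi(V)$. Join that point, within $\Psi(V)$, to any point with $|z|>r_0$. At the last crossing of $|z|=r_0$, the relation $i\tau\zeta=\lambda z-\omega$ bounds $\zeta$. By (6), the endpoint satisfies $\lambda|z|\le|\tau|\log|z|+O(1)$. This bounds $z$, and hence $\zeta$.

The cluster set of $\Psi$ at a point of the line $\Im\omega=c$ is therefore compact and connected. It lies in a discrete fibre of $\Phi$, so it is a single point. Thus $\Psi$ extends continuously to the line, and it remains a right inverse of $\Phi$.

The image $\gamma$ of the line is a simple curve, and $\overline U=U\cup\gamma$. So $U$ is a component of $\{u>c\}$. By (7) the tails of $\gamma$ lie in $D$. There $\lambda y=\Re\tau\,\log|z|+O(1)$ and $\lambda x=\Re\omega+O(\log|z|)$, which gives the stated limits.

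*Proof of (c).* Let $\Lambda$ be the lift, ending in $D$, of the vertical ray above $z_\xi$. It is a properly embedded line in the simply connected surface $X$, and it separates the two tails of $\gamma$. So $\gamma$ meets $\Lambda$, and
$$c(\lambda)\ge(\lambda-1)\Im z_\xi+\inf_\Lambda\,(y-\Re(\tau\zeta)).$$
The infimum is finite, since the function tends to $+\infty$ at both ends of $\Lambda$.

*Proof of (d). Step 1: a critical point.* On $\partial X$ we have $u=-\Re(\tau\zeta)$, which does not depend on $\lambda$. This function is real analytic and nonconstant on each boundary line. Let $\mathcal C$ be its countable set of critical values.

If $c\notin\mathcal C$, the level set $\mathcal L=\{u=c\}$ meets $\partial X$ transversally. The simple curve $\gamma$ cannot pass through such a point, so $\gamma\subset\{y>0\}$. If $\Phi$ had no critical point on $\gamma$, then local inverses and (7) would extend $\Psi$ to a larger half-plane. Hence there is $P=(z_P,\zeta_P)\in\gamma$ with $R(z_P)=\lambda$.

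*Step 2: a third arm.* The set $\mathcal L$ is a locally finite graph made of analytic arcs. At each interior critical point at least four edges meet, in distinct directions. The graph has no cycles, by the maximum principle.

The curve $\gamma$ supplies two arms from $P$. Choose two other edges at $P$. Continue each in $\mathcal L$ without backtracking, until it reaches $\partial X$ or else indefinitely. The four paths are disjoint apart from $P$. We claim that one of the two new paths reaches $y=0$ or has unbounded $y$.

Suppose $y$ is bounded on a path that continues indefinitely. Then $\Re(\tau\zeta)=\lambda y-c$ is bounded on it. By (6) and $\Re\tau>0$, so is $z$. The path leaves every compact set, so $\zeta\to\infty$ with $\Re\zeta$ bounded above. Since $\Im\tau\ne0$, this forces $\Re\zeta\to-\infty$.

In the coordinate $\zeta$, the surface $X$ contains a left half-plane. There $\partial u/\partial(\Im\zeta)\to\Im\tau\neq0$ uniformly as $\Re\zeta\to-\infty$. So each vertical line far to the left meets $\mathcal L$ only once. Two disjoint paths cannot both escape in this way, which proves the claim.

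*Step 3: the sheet.* Take this third arm and the two halves of $\gamma$. Cut each at its first point with $y\in\{0,Y_1\}$, where $Y_1$ is large. On these arms put
$$Z=\lambda(z-z_P),\qquad F=i\tau(\zeta-\zeta_P).$$
The map $F$ is injective. So is $Z$, because a change of sheet changes $u$ by a nonzero multiple of $2\pi\Im\tau$. On $\mathcal L$ we have $\Im Z=\Im F$, and this height is piecewise monotone by analyticity. The initial directions agree, because $dF/dZ=R/\lambda$ equals $1$ at $P$.

By Lemma 4, at least one of the two halves of $\gamma$ satisfies $|\alpha(F)-\alpha(Z)|<\pi$. Parametrize it by $s\in[0,1]$. We now use the secant argument from Hopf's proof of the Umlaufsatz. The quotient
$$\frac{F(s)-F(s')}{Z(s)-Z(s')},$$
extended by $R/\lambda$ on the diagonal, is continuous and nonzero on $[0,1]^2$. Let $\Theta(s,s')$ be its continuous argument with $\Theta(0,0)=0$. Then $|\Theta(1,0)|<\pi$.

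For $s=1$ and $s'<1$, the numerator and denominator both lie in the open upper half-plane. So the quotient is never a negative real number there. It follows that $|\Theta(1,1)|\le\pi$.

The function $\vartheta=\Im(\operatorname{Log}(i\tau)+\log f'-\zeta)$ is a continuous argument of $R$ on $X$. Hence $\vartheta(P)\in2\pi\mathbb Z$ and $\Theta(1,1)=\vartheta(\text{tip})-\vartheta(P)$.

As $Y_1\to\infty$, the tip tends to infinity in $D$. There $0<\Im\zeta<\pi$ and $\log f'\to0$, while $\Im\operatorname{Log}(i\tau)\in(0,\pi)$ is fixed. So $|\vartheta(\text{tip})|<\pi$ for large $Y_1$. Therefore $|\vartheta(P)|<2\pi$, and $\vartheta(P)=0$. This is (8). ∎

## 5. Counting critical points

Call $\xi$ *regular* if $\xi\notin f(\mathbb R)$, $\xi$ is a regular value of $G$, and $R'\ne0$ on
$$\Gamma=\{z\in\mathbb H:\ R(z)\in(|\tau|,\infty)\}.$$
Almost every $\xi$ is regular. The second condition holds almost everywhere by Sard's theorem. For the third, note that $R'/R=N-R/(i\tau)$. So a failure puts $\xi$ in the image of the null set $\{i\tau N\in(0,\infty)\}$ under $f-f'/N$.

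Fix a regular $\xi$. The fibre $G^{-1}(\xi)$ is finite, because $G=f$ on $\mathbb R$ and $|G-z|\le C$ outside $Q$.

For $\lambda>|\tau|$ let
$$\varphi^*(\lambda)=\min_{y>0}\,(\lambda y-\varphi(y)).$$
The minimum is attained at the point $b(\lambda)$ where $a(b)=1/\lambda$, and $(\varphi^*)'=b>0$.

Each component of $\Gamma$ is an open arc parametrized by $\lambda=R(z)$. On $\Gamma$, define $\zeta$ by (8) and put
$$L=\lambda y-\Re(\tau\zeta)-\varphi^*(\lambda).$$
Along $\Gamma$ we have $e^\zeta=f-\xi$, so $i\tau\,d\zeta=\lambda\,dz$. Therefore
$$dL/d\lambda=y-b(\lambda).\tag{9}$$
So the critical points of $L$ are exactly the solutions of $G(z)=\xi$.

At such a point, $a^2R'=iW/\tau$ and $L''=\Im(1/R')+a^2/a'$. By (5),
$$j=|\tau|^2a^2\big(a^2|R'|^2-a'\Im R'\big)=|\tau|^2a^2a'|R'|^2\,L''.\tag{10}$$
Thus $j>0$ at local minima of $L$, and $j<0$ at local maxima. At these points we also have $L=\varphi(y)-\Re(\tau\zeta)$. By (1),
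$$mH=e^{q(L+\kappa)}|f'|^2,\qquad\text{where }\kappa=\Re(\tau\operatorname{Log}(i\tau)).\tag{11}$$
By (2), $q|\kappa|\le C$.

**Localization.** Let $E=Q\cup\{z\in\mathbb H:|G(z)|\le\rho\}$. By (3), $E\subset\{|z|\le C\}$ with $C$ absolute.

If $|\xi|\le\rho$, we keep all arcs of $\Gamma$. If $|\xi|>\rho$, then $|R|<|\tau|$ on $\partial Q\cap\mathbb H$, so no arc crosses $\partial Q$. In that case we keep only the arcs in $Q$. Either way, the critical points on the kept arcs form the set $E\cap G^{-1}(\xi)$.

Put $\chi=1$ if $\xi\in f(\mathbb H)$ and $|\xi|\le\rho$, and $\chi=0$ otherwise.

Let $h$ be a noncritical value of $L$. On the kept arcs, let $n_{\max}(h)$ and $n_{\min}(h)$ count the local maxima and minima with $L>h$. Let $n_\uparrow(h)$ count the *upcrossings*, that is, the points where $L=h$ and $L'>0$.

**Lemma 6.** $n_{\max}(h)-n_{\min}(h)\ge n_\uparrow(h)-\chi$.

*Proof.* The set $\Gamma$ is bounded, since $R\to0$ at infinity. As $\lambda$ increases to its supremum on an arc, $z$ converges to a real point or to the pole $z_\xi$ of $R$. The pole is simple, so at most $\chi$ kept arcs end there. Near a real endpoint, $L'<0$ by (9).

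Start at a minimum above level $h$, or at an upcrossing, and move forward while $L$ increases. Different starting points give disjoint intervals. With at most $\chi$ exceptions, each interval ends at its own maximum above level $h$. ∎

Put $h_0=(3Y+\pi)|\tau|$, so that $qh_0\le C$. Define the potential
$$\ell=\varphi(y)-\Re(\tau\zeta)\quad\text{on }X\cap\{y>0\}.$$

**Lemma 7.** Let $\chi=1$. For all but countably many $h>h_0$ there is an upcrossing $z(h)$ of level $h$ with the following properties, where $\lambda=R(z(h))$.

(a) The lift of $z(h)$ given by (8) lies on $\partial U_\lambda$.

(b) $U_\lambda$ contains no point with $y<Y$ and $\ell>h$.

*Proof.* Let $\lambda_0=\varphi'(1)\in(|\tau|,3|\tau|]$. Then $\varphi^*(\lambda_0)=\varphi'(1)-\varphi(1)\ge0$. Also $c(\lambda_0)\le h_0$, and $\Psi_{\lambda_0}$ maps $\{\Im\omega>h_0\}$ into $D$.

We have $\varphi^*(\lambda)\le1-\varphi(1/\lambda)=O(\log\lambda)$. By Proposition 5(a) and (c), the function $c-\varphi^*$ is continuous and tends to $+\infty$. For $h>h_0$, let $\lambda(h)$ be the first $\lambda>\lambda_0$ at which it equals $h$.

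Both $\lambda(h)$ and $c(\lambda(h))=h+\varphi^*(\lambda(h))$ are strictly increasing in $h$. So Proposition 5(d) applies for all but countably many $h$. It gives a point $z(h)\in\Gamma$ with $R(z(h))=\lambda(h)$ and property (a). By (8), $L(z(h))=h$.

Since $\lambda(h)$ is increasing, an interval of $\Gamma$ on which $L$ decreases contains at most one point $z(h)$. Hence $z(h)$ is an upcrossing for all but countably many $h$.

To prove (b), suppose $P'\in U_{\lambda(h)}$ and $\ell(P')>h$. For $\lambda_0\le\lambda\le\lambda(h)$,
$$u_\lambda(P')\ge\ell(P')+\varphi^*(\lambda)>h+\varphi^*(\lambda)\ge c(\lambda).$$
So $\Psi_\lambda(\Phi_\lambda(P'))$ is defined and continuous on this interval. The set of $\lambda$ for which it equals $P'$ is closed and contains $\lambda(h)$. It is also open, because $P'$ is noncritical for each such $\lambda$. Hence it contains $\lambda_0$. Since $u_{\lambda_0}(P')>h_0$, we get $P'\in D$, that is, $y\ge Y$. ∎

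Lemmas 6 and 7 give
$$n_{\min}(h)-n_{\max}(h)\le\chi\,\mathbf 1_{\{h\le h_0\}}\quad\text{for almost every }h.$$
Integrating against $qe^{qh}\,dh$ yields
$$\sum_{z\in E,\ G(z)=\xi}e^{qL(z)}\operatorname{sgn}j(z)\le\chi\,e^{qh_0}.$$
The function $mHj$ is integrable on $E$, because $f$ is analytic across $\mathbb R$ and $\beta'>0$. Integrating over $\xi$, the area formula and (11) give the **signed area inequality**
$$\int_E mHj\,dA\le\pi\rho^2e^{q(h_0+\kappa)}\le C.\tag{12}$$

On $E\setminus Q$, (3) and (5) give $H\le C$ and $|j|\le C(1+|\tau|a')$. By (4),
$$\beta\int_{E\setminus Q}mH|j|\,dA\le C.\tag{13}$$

## 6. Proof of Theorem 1

Write $t=t_1+it_2$ and $d=1-a'$. We have $tNH=H_x-iH_y$ and $|t|^2|N|^2H=\Delta H$. Expanding (5) with the help of (1) gives
$$q\beta Hj=a^2\Delta H+a(2\beta-t_1d)H_y-at_2dH_x+\beta(q-pa')H.$$
From $am'=m(q-pa')$ we get
$$(ma^2)'=ma(\beta+1-t_1d),\qquad(ma)'=m(q-pa'+a').$$
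Since $p+\beta-1=q$, these formulas combine into the identity
$$\beta\,mHj=(1-a')\,mH+\operatorname{div}\mathbf V,\qquad \mathbf V=\frac{ma}{q}\big(aH_x-t_2dH,\ \ aH_y+(\beta-1)H\big).$$

Integrate this over $Q$. There is no flux through the real axis, because $ma=O(y^{\beta'})$. On the other three sides, $H$ and $\nabla H$ are bounded by (3). The numbers $a$, $|t_2|$ and $1-\beta$ are at most $4/|\tau|$, and $1/q=|\tau|^2/4$. So $|\mathbf V|\le C|\tau|am\le C$ on those sides. In both cases (I) and (II), therefore,
$$\Big|\beta\int_QmHj\,dA-\int_Q(1-a')\,mH\,dA\Big|\le C.\tag{14}$$

Now take case (I). By (12), (13) and (14),
$$\int_Q(1-a')\,mH\,dA\le C.$$
The integrand is nonnegative. For $\delta/2\le y\le\delta$ we have $1-a'\ge2/9$ and $m\ge\delta^{\beta-1}/C$. Hence, with $\beta'=\beta$,
$$\int_{\delta/2}^{\delta}\int_{-3}^3H\,dx\,dy\le C\delta^{1-\beta'}.\tag{15}$$

It remains to return to $g$. For $r$ close to $1$, choose $\delta=(r-1/r)/2$. The map $w\mapsto w+1/w-i\delta$ sends the sector
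$$\{se^{i\theta}:\ 1.8\,\delta\le s-1/s\le2\delta,\ \ \pi/3\le\theta\le2\pi/3\}$$
into the rectangle in (15). The logarithm of its derivative is bounded on the sector.

Apply (15) to six rotations of $g$. This gives $\int M_t(g,s)\,ds\le C\delta^{1-\beta'}$, where the integral is over an interval of length comparable to $\delta$ that ends at $r$. The function $|g'^{\,t}|$ is subharmonic, also at infinity, so $M_t(g,s)$ is nonincreasing in $s$. Thus
$$M_t(g,r)\le C(r-1)^{-\beta'}.$$
Monotonicity covers the remaining $r\le2$. ∎

## 7. Proof of Theorem 2

We work in case (II). Fix $0<\eta<1$. Call a local minimum $z_0$ of $L$ *good* if $z_0\in Q$ and $j(z_0)\ge\eta$.

**Lemma 8.** There is $\sigma=\sigma(\eta,K)>0$ with the following property. Let $z_0$ be good and let $L(z_0)<h<L(z_0)+\sigma$. Then the interval of increase of $L$ that starts at $z_0$ contains an upcrossing $z_1$ of level $h$. This upcrossing is not the point $z(h)$ of Lemma 7.

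*Proof.* Let $y_0=\Im z_0$. The distance $|f(z_0)-\xi|=|\tau|a|f'(z_0)|$ is comparable to $y_0|f'(z_0)|$. By Koebe's distortion theorem, $|R|\le C/y_0$ on a disk of radius $y_0/C$ about $z_0$.

Measure $z$ and $a$ in units of $y_0$, and $R$ and $\lambda$ in units of $1/y_0$. Take $\ell$ on the sheet given by (8) at $z_0$. The derivatives of $R$, $\varphi$ and $\ell$ of orders one to three are now bounded on a fixed disk, uniformly in $\varepsilon$. The same holds for $b$ near $R(z_0)$.

Since $\nabla\ell=(-\Im R,\ \varphi'-\Re R)$, the point $z_0$ is critical for $\ell$, and $\ell(z_0)=L(z_0)$. By (10),
$$\det D^2\ell(z_0)=-|R'|^2-\varphi''\,\Im R'=-\frac{j}{|\tau|^2a^4}\le-\eta/C.$$
So there are a unit vector $e$ and a radius $r_1=r_1(\eta,K)<1/2$ such that $\partial_e^2\ell\ge\eta/C$ on $|z-z_0|\le2r_1$. In particular,
$$\ell(z_0\pm r_1e)\ge L(z_0)+\eta r_1^2/C.$$

By (10), we also have $|R'(z_0)|\ge\eta/C$ and $L''(z_0)\ge\eta/C$. So $R$ has an inverse with bounded derivatives on a disk about $R(z_0)$. The radius and the bounds depend only on $\eta$ and $K$. By (9), for small $\sigma$ the upcrossing $z_1$ exists and $|z_1-z_0|\le C_\eta\sqrt\sigma$. Decrease $\sigma$ so that $|z_1-z_0|\le r_1$ and $\ell(z_1\pm r_1e)>L(z_0)+\sigma$.

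Let $\lambda=R(z_1)$. The function $u_\lambda=\ell-\varphi+\lambda y$ has a nondegenerate saddle at $z_1$. Since $\varphi$ is concave, $u_\lambda$ is strictly convex on the segment from $z_1-r_1e$ to $z_1+r_1e$. The two halves of this segment therefore lie in $\{u_\lambda>u_\lambda(z_1)\}$, and they start in the two opposite sectors of that set at $z_1$.

If $z_1=z(h)$, then $U_\lambda$ contains one of these sectors, by Lemma 7(a) and Proposition 5(b). So it contains one of the points $z_1\pm r_1e$. There $\ell>h$ and, in the original units, $y<2\le Y$. This contradicts Lemma 7(b). ∎

Let $j_0$ be the expression (5) with $a=y$ and $a'=1$. Since $1/\tau-1/2=-\bar t/4$,
$$j_0=|\tau|^2\Big(\big|\bar t/4+iyN\big|^2-\tfrac14\Big).$$
By (3), $|j-j_0|\le C(\varepsilon+y)$ on $Q$. Put $I=\int_QmH\,dA$, which is finite.

**Lemma 9.** There is $c_1=c_1(K)>0$ such that $\int_QmH|j_0|\,dA\ge c_1I$.

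*Proof.* Tile $Q$ by the squares $[l2^{-n},(l+1)2^{-n}]\times[2^{-n},2^{1-n}]$. By (3), $mH$ is comparable to a constant on each square. So it suffices to bound from below the mean of $|j_0|$ on each square.

Suppose there is no such bound. Rescale and use normal families, recalling that $y|N|\le C$. We obtain $t\in K$ and a holomorphic $N$ on $\mathbb H$ with $|\bar t/2+2iyN|=1$ on a square. Put $N^*(w)=\overline{N(\bar w)}$. Polarizing gives
$$\big(\bar t/2+(z-w)N(z)\big)\big(t/2-(z-w)N^*(w)\big)=1\qquad(z,\bar w\in\mathbb H).$$
Fixing $w$ shows that $N$ is rational. So this is an identity of rational functions. Setting $w=z$ gives $|t|=2$, a contradiction. ∎

Let $n_{\rm good}(h)$ count the good minima with $L<h<L+\sigma$. Lemmas 6, 7 and 8 give
$$n_{\min}(h)-n_{\max}(h)+n_{\rm good}(h)\le\chi\,\mathbf 1_{\{h\le h_0\}}\quad\text{for almost every }h.$$
Integrate over $h$ and $\xi$ as in (12), and use (13). This yields
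$$\int_QmHj\,dA+(e^{q\sigma}-1)\int_{Q\cap\{j\ge\eta\}}mHj\,dA\le C.$$
By (14) and $a'\le1+2\varepsilon$, the first integral is at least $-C(\varepsilon I+1)$. So the second integral is at most $C_\eta(\varepsilon I+1)$. Since $|j|=2\max(j,0)-j$, it follows that
$$\int_QmH|j|\,dA\le2\eta I+C_\eta(\varepsilon I+1).$$
Splitting $Q$ at $y=\varepsilon$ gives $\int_Qy\,mH\,dA\le\varepsilon I+C_\varepsilon$. Lemma 9 now yields
$$c_1I\le(2\eta+C_\eta\varepsilon)\,I+C_{\eta,\varepsilon}.$$
Choose $\eta\le c_1/4$, and then $\varepsilon$ with $C_\eta\varepsilon\le c_1/4$. Both depend only on $K$. We get $I\le C$, uniformly in $g$ and $\delta$.

Since $m\ge y^{\beta'-1}/C$, this proves (15) with $\beta'=\beta-q\varepsilon<\beta$. The last part of Section 6 completes the proof. ∎

## 8. Proof of Corollary 3

**Lower bounds.** For $t\neq0$ let $\nu=-k\bar t/|t|$. The map $z^{1+\nu}$ on the right half-plane has the $k$-quasiconformal extension $z(-\bar z)^\nu$. The $t$-th power of its derivative has modulus comparable to $|z|^{-k|t|}$. After Möbius normalization, this standard example gives $B_k(t)\ge k|t|-1$. Letting $k\to1$ gives $B(t)\ge|t|-1$.

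**Part 1.** Goluzin's inequality [13] states that $|\log g'(w)|\le-\log(1-|w|^{-2})$ for $g\in\Sigma$. Hence
$$M_t(g,r)\le(1-r^{-2})^{-|t-t'|}\,M_{t'}(g,r).\tag{16}$$
Let $A(s,r)$ be the supremum of $M_t(g,r)/2\pi$ over all $g\in\Sigma$ and $|t|=s$.

For $s\ge2$, Theorem 1 and (16) give $A(s,r)\le C_s(r-1)^{1-s}$. For $0<s<2$, Theorem 2, (16) and compactness of the circle $|t|=s$ give $A(s,r)\le C_s(r-1)^{-\beta_s}$ with $\beta_s<s^2/4$. This proves part 1.

**Part 2.** Normalize $\phi(0)=0$ and $\phi'(0)=1$. Up to an additive constant, $g(w)=1/\phi(1/w)$ lies in $\Sigma$, and
$$\log\phi'(z)=\log g'(1/z)+2\log(\phi(z)/z).$$
Since $\phi$ is bounded, the last term has finite Dirichlet integral. So it is $O\big(\sqrt{\log(1/(1-|z|))}\big)$. The means of $|\phi'^{\,t}|$ therefore have growth exponent $\beta_g(t)\le|t|^2/4<1$, and they are integrable in the radius.

**Part 3.** We use holomorphic interpolation in the manner of Astala [1]. Let $g$ have a $k$-quasiconformal extension. Multiply its Beltrami coefficient by $\nu/k$. This gives a holomorphic family $g_\nu\in\Sigma$, $|\nu|<1$, with $g_0(w)=w$ and $g_k=g$.

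Integrals below are over $|w|=r$, with respect to $d\theta/2\pi$. Let $\mu$ be the probability density proportional to $|g'^{\,t}|$. Put
$$\mathcal E=\int\mu\log\mu,\qquad\psi(\nu)=\int\mu\log g_\nu',\qquad A=A(k|t|,r).$$
By Jensen's inequality, $\Re(t'\psi(\nu))\le\mathcal E+\log A$ whenever $|t'|=k|t|$. The argument of $t'$ is arbitrary, so
$$k|t|\,|\psi(\nu)|\le\mathcal E+\log A.$$
Since $\psi(0)=0$, the Schwarz lemma gives $|t\psi(k)|\le\mathcal E+\log A$. Therefore
$$\log\frac{M_t(g,r)}{2\pi}=\Re(t\psi(k))-\mathcal E\le\log A(k|t|,r).$$
The bounds on $A$ from part 1 finish the proof.

**Part 4.** We use two standard facts.

- Up to a Möbius map, every $k$-quasicircle is the image of the unit circle under some $g\in\Sigma$ with a $k_1$-quasiconformal extension, where $k_1=2k/(1+k^2)$ [16].
- If $\beta_g(s)<s-1$ for some $s>0$, then this quasicircle has dimension at most $s$ [13, *Boundary Behaviour*, Chapter 10].

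At $s_0=1+k^2$ we have $k_1s_0=2k<2$. Part 3 gives $B_{k_1}(s_0)<k^2=s_0-1$. By (16), $B_{k_1}$ is continuous, so $B_{k_1}(s)<s-1$ for some $s<s_0$. Hence $\mathcal D(k)\le s<1+k^2$. ∎

## References

1. K. Astala, Area distortion of quasiconformal mappings, *Acta Math.* 173 (1994).
2. A. Baranov and H. Hedenmalm, Boundary properties of Green functions in the plane, *Duke Math. J.* 145 (2008).
3. J. Becker and Ch. Pommerenke, On the Hausdorff dimension of quasicircles, *Ann. Acad. Sci. Fenn. Ser. A I Math.* 12 (1987).
4. I. Binder, Phase transition for the universal bounds on the integral means spectrum, *Nonlinearity* 22 (2009).
5. I. Binder, O. Ivrii, I. Prause and S. Smirnov, Brennan's conjecture and the universal integral means spectrum, arXiv:2610.23853.
6. J. E. Brennan, The integrability of the derivative in conformal mapping, *J. London Math. Soc.* 18 (1978).
7. H. Hedenmalm, Bloch functions and asymptotic tail variance, *Adv. Math.* 313 (2017).
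8. H. Hedenmalm, Geometric folding and maximal asymptotic variance, arXiv:2611.09697.
9. H. Hedenmalm and S. Shimorin, Weighted Bergman spaces and the integral means spectrum of conformal mappings, *Duke Math. J.* 127 (2005).
10. H. Hedenmalm and A. Sola, Spectral notions for conformal maps: a survey, *Comput. Methods Funct. Theory* 8 (2008).
11. O. Ivrii, Quasicircles of dimension $1+k^2$ do not exist, arXiv:1511.07240.
12. OpenAI, *Brennan's conjecture and sharp inverse-square integral means*, and *A strict inverse-first-power bound for univalent functions*, preprints (2026), as described in [5].
13. Ch. Pommerenke, *Univalent Functions*, Vandenhoeck & Ruprecht, 1975; and *Boundary Behaviour of Conformal Maps*, Springer, 1992.
14. I. Prause, Quasidisks and twisting of the Riemann map, arXiv:1611.06734.
15. I. Prause and S. Smirnov, Quasisymmetric distortion spectrum, *Bull. London Math. Soc.* 43 (2011).
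16. S. Smirnov, Dimension of quasicircles, *Acta Math.* 205 (2010).
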